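\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title[Rigidity for convex entire solutions]{Rigidity for convex entire solutions of hyperbolic polynomial and Hessian quotient equations}
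\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every elliptic hyperbolic polynomial \(P\), we show that the convex entire viscosity solutions of \(P(D^2u)=1\) are quadratic polynomials. The same holds for admissible solutions whose ratio to a coercive convex function is close to one at infinity. We also prove rigidity for convex entire solutions of \(\sigma_k/\sigma_l=1\) in the full range \(0\le l<k\le n\), and of Krylov's equation. No rate of growth is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let \(P\) be a homogeneous polynomial of degree \(k\ge1\) on the space \(\Sym_n\) of real symmetric matrices. We call \(P\) a \emph{G\aa rding operator} if it is positive on positive definite matrices, \(t\mapsto P(X+t\Id)\) has only real roots for every \(X\), and the matrix \(DP(\Id)\) is positive definite. Its cone \(\Gamma\) is the component of \(\{P>0\}\) containing \(\Id\). We classify the convex solutions of
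\begin{equation}\label{eq:main}
 P(D^2u)=1\qquad\text{in }\R^n
\end{equation}
and of the Hessian quotient equations.

\begin{theorem}\label{thm:main}
Let \(P\) be a G\aa rding operator. Every convex viscosity solution of \eqref{eq:main} is a quadratic polynomial.
\end{theorem}

\begin{theorem}\label{thm:near}
There is \(\eps=\eps(n,k)>0\) with the following property. Let \(P\) be a G\aa rding operator of degree \(k\), and let \(u\in C^2(\R^n)\) solve \eqref{eq:main} with \(D^2u\in\Gamma\). Suppose that some convex function \(v\), tending to \(+\infty\) at infinity, satisfies
\[
 \limsup_{|x|\to\infty}\,\Bigl|\frac{u(x)}{v(x)}-1\Bigr|<\eps .
\]
Then \(u\) is a quadratic polynomial.
\end{theorem}

\begin{theorem}\label{thm:quotient}
Let \(0\le l<k\le n\), \(a_0,\dots,a_{l-1}\ge0\), and \(a_l>0\). If \(u\in C^2(\R^n)\) is convex and
\begin{equation}\label{eq:krylov}
 \sigma_k(D^2u)=\sum_{j=0}^l a_j\sigma_j(D^2u)>0\qquad\text{in }\R^n,
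\end{equation}
then \(u\) is a quadratic polynomial. In particular, this applies to \(\sigma_k/\sigma_l=1\).
\end{theorem}

Here \(\sigma_j\) is the \(j\)-th elementary symmetric function of the eigenvalues, and \eqref{eq:krylov} is the equation of Krylov \cite{Krylov}. Theorem~\ref{thm:main} covers the real, complex and quaternionic \(k\)-Hessian operators, the operators \(\sigma_k(\Delta u\,\Id-D^2u)\) for \(n\ge2\), the \(p\)-Monge--Amp\`ere operator \(\prod(\lambda_{i_1}+\dots+\lambda_{i_p})\), and products of these. It requires no symmetry of \(P\). The condition \(DP(\Id)>0\) cannot be removed: if \(DP(\Id)\xi=0\) with \(\xi\neq0\), then \(c|x|^2+(\xi\cdot x)^4\) solves \eqref{eq:main} for a suitable \(c>0\).

\vspace{0.7\baselineskip}

For \(P=\det\), Theorem~\ref{thm:main} is the theorem of J\"orgens, Calabi and Pogorelov \cite{Jorgens,Calabi,Pogorelov}. Chang and Yuan \cite{CY} treated almost convex solutions of \(\sigma_2=1\), and Shankar and Yuan \cite{SY} treated all semiconvex ones. The closest earlier work is that of Zhou and Zhu \cite{ZZ}, who proved that convex \(C^2\) entire solutions of \(\sigma_k=1\) are quadratic for \(3\le k\le n-1\). Chen, Hu and Sheng \cite{CHS} proved the analogue for the complex Monge--Amp\`ere equation, where convexity outside a compact set suffices. Both proofs use a Jacobi inequality particular to the operator. Ren and Sun \cite{RS} treated sum Hessian equations.

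Results without convexity have usually required quadratic behavior at infinity. Hu and Jiao \cite{HJ} proved rigidity for \(\sigma_k=1\) when \(u\ge b|x|^2-B\) with \(b>0\). Y.~Wang \cite{Wang} proved it for the complex Monge--Amp\`ere equation when \(u\) is asymptotic to a positive quadratic solution. In Theorem~\ref{thm:near} the function \(v\) may grow at any rate in each direction.

For quotients, Bao, Chen, Guan and Ji \cite{BCGJ} proved rigidity for \(\sigma_n/\sigma_l=1\) under a growth bound, which Cao and Jiang \cite{CJ} removed. Qiu, Yan, Zhou and Zhu \cite{QYZZ} proved rigidity for semiconvex solutions when \(k-l\le2\). These results leave the range \(l\ge1\), \(l+3\le k\le n-1\), in which interior Hessian estimates fail even for convex solutions \cite{Lu}. Theorem~\ref{thm:quotient} includes this range. Table~\ref{tab:results} gives a summary.

\begin{table}[t]
\centering
\caption{Conditions under which entire solutions are quadratic.}
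\label{tab:results}
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lll@{}}
\toprule
Work & Operator & Assumption\\
\midrule
Shankar--Yuan \cite{SY} & \(\sigma_2\) & Semiconvex\\
Zhou--Zhu \cite{ZZ} & \(\sigma_k\) & Convex\\
Hu--Jiao \cite{HJ} & \(\sigma_k\) & Quadratic lower bound\\
Chen--Hu--Sheng \cite{CHS} & \(\det u_{i\bar j}\) & Convex outside a compact set\\
Cao--Jiang \cite{CJ} & \(\sigma_n/\sigma_l\) & Strictly convex\\
Qiu--Yan--Zhou--Zhu \cite{QYZZ} & \(\sigma_k/\sigma_l\), \(k-l\le2\) & Semiconvex\\
\midrule
Theorem~\ref{thm:main} & Any G\aa rding operator & Convex\\
Theorem~\ref{thm:near} & Any G\aa rding operator & Close to convex at infinity\\
Theorem~\ref{thm:quotient} & Any \(\sigma_k/\sigma_l\), and \eqref{eq:krylov} & Convex\\
\bottomrule
\end{tabular}
\end{table}

Some hypothesis beyond admissibility is needed, as Warren's examples \cite{Warren} show. Chang and Yuan conjectured that semiconvexity is enough for \(\sigma_k=1\). We do not settle this for \(3\le k\le n-1\), since our estimates depend on the convexity of sections.

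\vspace{0.7\baselineskip}

The proofs never estimate third derivatives. If a section has John ellipsoid given by a matrix \(A\), we measure lengths by \(G(A)=(D\log P(A))^{-1}\). This shortens the directions that the equation does not control. Related rescalings appear in \cite{ZZ,CHS}. Cutting a section by a tilted plane, in the spirit of Caffarelli \cite{Caff}, gives an Alexandrov estimate in this metric. It follows that the ellipsoids of \(G\) shrink like a power of the height. We then bound second differences by the Alexandrov--Bakelman--Pucci method, as in \cite{CC}. The comparison function combines a section, as in \cite{CG}, with an indefinite admissible quadratic, as in \cite{Mooney}. Polynomial losses are harmless because the ellipsoids shrink at a power rate.

For quotients the same estimate applies when the \(l+1\) largest eigenvalues are comparable. Otherwise we rescale to a limit with an infinite eigenvalue. We show that this limit splits, and we induct on \(l\). The Legendre--Lewy transform is used as in \cite{CY,SY}. The scheme of splitting, induction and Savin's theorem follows \cite{ZZ,QYZZ}; here the transformed equation is not uniformly elliptic, and the splitting needs a different argument.

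Section~\ref{sec:algebra} collects the algebra and the results we quote. Section~\ref{sec:estimates} proves the interior estimate, and Section~\ref{sec:quotient} studies limits of quotient equations. The three theorems are proved in Section~\ref{sec:entire}.

\section{G\aa rding operators and their metrics}\label{sec:algebra}

Write \(X:Y=\tr(XY)\) and \(X[y]=y^TXy\). The symbol \(\le\) denotes the usual matrix order, and \(X\preceq Y\) means \(Y-X\in\overline\Gamma\). Thus \(X\le Y\) implies \(X\preceq Y\).

By G\aa rding's theory \cite{Garding}, \(\Gamma\) is a convex cone and \(P^{1/k}\) is concave on it. For \(A\in\Gamma\) and \(X\in\Sym_n\),
\[
 P(A+tX)=P(A)\prod_{i=1}^k(1+t\mu_i)
\]
with real \(\mu_i\), and \(X\succeq0\) exactly when all \(\mu_i\ge0\). Hence \(X\preceq tA\) exactly when all \(\mu_i\le t\). If \(X\succeq0\) and \(P(X)>0\), then \(X\in\Gamma\). Put
\[
 F(A)=D\log P(A),\qquad G(A)=F(A)^{-1}.
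\]
Then \(\sum\mu_i=F(A):X\) and \(\prod\mu_i=P(X)/P(A)\). Also \(G(tA)=tG(A)\).

\begin{lemma}\label{lem:algebra}
Let \(A,B\in\Gamma\) and \(t>0\). Then \(F(A)>0\), and the following hold.
\begin{enumerate}
\item[(a)] If \(X\succeq0\), then \(X\preceq(F(A):X)A\). In particular \(G(A)\preceq nA\).
\item[(b)] If \(A\preceq tB\), then \(G(A)\le kt\,G(B)\).
\item[(c)] If \(0\le X\preceq tA\), then \(X\le kt\,G(A)\).
\item[(d)] If \(B\preceq tA\), then \(A\preceq t^{k-1}\dfrac{P(A)}{P(B)}B\).
\end{enumerate}
\end{lemma}

\begin{proof}
The largest of the nonnegative numbers \(\mu_i\) is at most their sum, which gives the first claim in (a). If \(A\preceq tB\) and \(X\ge0\), then \(X\preceq t(F(A):X)B\), so \(F(B):X\le kt\,F(A):X\). Taking \(B=\Id\) shows \(F(A)>0\). Now (b) follows, and so does the rest of (a), since \(F(A):G(A)=n\). In (c) we have \(F(A):X\le kt\) with both matrices nonnegative. In (d) the numbers \(\mu_i\) of \(B\) relative to \(A\) lie in \((0,t]\) and have product \(P(B)/P(A)\), which bounds the smallest from below.
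\end{proof}

A linear change of variables takes G\aa rding operators to G\aa rding operators, and \(G(A)\) transforms like a Hessian. Let \(S_P=\{X\in\Gamma:P(X)\ge1\}\). A \emph{viscosity solution} of \eqref{eq:main} is a function whose upper tests have Hessian in \(S_P\) and whose lower tests have Hessian outside the interior of \(S_P\).

We quote two results. The first is the contact set inequality; see \cite[Chapter 3]{CC} and \cite[Appendix]{CIL}. Let \(f\) be semiconvex near the closure of a bounded open set \(D\). Let \(\cC\) be the set of points at which \(f-q\cdot y\) attains its maximum over \(\overline D\) for some \(|q|\le r\). If \(\cC\subset D\), then
\begin{equation}\label{eq:abp}
 |B_r|\le\int_{\cC}|\det D^2f|,\qquad D^2f\le0\ \text{ a.e. on }\cC .
\end{equation}
In particular, a \(C^{1,1}\) function that solves a degenerate elliptic equation almost everywhere is a viscosity solution.

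The second is Savin's theorem \cite{Savin}. Let \(\cE\) be continuous and nondecreasing on \(\Sym_n\), with \(\cE(M)=0\), and suppose it is \(C^2\) and uniformly elliptic near \(M\). There is \(\epsilon>0\) such that every viscosity solution of \(\cE(D^2w)=0\) with \(|w-\frac12M[y]|\le\epsilon\) in \(B_1\) satisfies \([D^2w]_{C^\alpha(B_{1/2})}\le C\). The constants depend only on \(n\) and on the bounds for \(\cE\) near \(M\).

\begin{lemma}\label{lem:EK}
Let \(\cK\subset\Sym_n\) be bounded. Suppose that for each \(H\in\cK\) there is \(L_H\) with \(c\Id\le L_H\le C\Id\) and \(L_H:(H'-H)\ge0\) for all \(H'\in\cK\). If \(u\in C^{1,1}_{\rm loc}(\R^n)\) and \(D^2u\in\cK\) a.e., then \(u\) is quadratic.
\end{lemma}

\begin{proof}
The operator \(X\mapsto\inf_{H\in\cK}L_H:(X-H)\) is concave, uniformly elliptic, and zero on \(\cK\). The Evans--Krylov estimate \cite[Chapter 6]{CC} gives \([D^2u]_{C^\alpha(B_R)}\le CR^{-\alpha}\) for all \(R\).
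\end{proof}

\section{Interior estimates}\label{sec:estimates}

We isolate the properties of the equation that the estimate uses. Fix a G\aa rding operator \(P\), a convex set \(S\subset\Gamma\) with \(S+\overline\Gamma\subset S\), and a set \(\cA\subset S\) of positive semidefinite matrices. Assume that for some \(K\ge1\), every \(H\in\cA\) has the following properties.
\begin{enumerate}
\item[(A1)] There is \(L_H\ge F(H)\) with \(L_H:H\le K\) and \(L_H:(B-H)\ge0\) for all \(B\in S\).
\item[(A2)] If \(B\in S\), \(t\ge1\) and \(0\le B\preceq tH\), then \(H\preceq Kt^KB\).
\end{enumerate}
Note that \(L_H:X\ge0\) for \(X\succeq0\), because \(H+X\in S\). Constants in this section depend only on \(n,k,K\).

\begin{definition}\label{def:tame}
Let \(u:\R^n\to(-\infty,\infty]\) be convex and lower semicontinuous, and finite on some ball. We call \(u\) \emph{tame} if
\begin{enumerate}
\item[(T1)] \(D^2u\in\cA\) almost everywhere in the interior of \(\{u<\infty\}\);
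\item[(T2)] \(u\) is the increasing limit of convex functions \(u_j\in C^{1,1}_{\rm loc}(\R^n)\) such that, for a.e.\ \(x\), either \(P(D^2u_j(x))=0\) or \(D^2u_j(x)\le H\) for some \(H\in\cA\).
\end{enumerate}
\end{definition}

These conditions are invariant under affine changes of variables, under quadratic rescaling, and under adding affine functions.

Let \(u\) be tame, and let \(V\) be the largest subspace along which it is affine. After subtracting a linear function, \(u\) is invariant under \(V\). So are the \(u_j\), since \(u_j\le u\). A \emph{section} is a nonempty set \(\Sigma=\{u<\ell\}\) that is bounded modulo \(V\), where \(\ell\) is affine and \(V\)-invariant. Sections exist, because the Legendre transform of \(u\) on \(\R^n/V\) is finite on an open set \cite[Sections 13--14]{Rockafellar}. The \emph{depth} of \(\Sigma\) is \(h=\max(\ell-u)\). John's lemma provides a point \(z\) and a matrix \(A\ge0\) with kernel \(V\) such that
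\begin{equation}\label{eq:john}
 \{A[y-z]<h\}\subset\Sigma\subset\{A[y-z]\le n^2h\}.
\end{equation}
We call \(A\) a \emph{shape} of \(\Sigma\). Lemma~\ref{lem:shape} shows that \(A\in\Gamma\), so we may define the bounded ellipsoid
\[
 E=\{y:G(A)[y]\le h\}.
\]

\begin{theorem}\label{thm:interior}
Let \(u\) be tame, and let \(\Sigma\) be a section whose depth is attained at \(x_*\). Then \(u\) is \(C^{1,1}\) in \(x_*+cE\), and \(D^2u\le C\,G(A)\) there.
\end{theorem}

\subsection{The geometry of sections}

\begin{lemma}\label{lem:shape}
For every shape \(A\) there are \(B,H\in\cA\) with \(B\le CA\) and \(A\le CH\). If \(A,A'\) are shapes with \(A\preceq tA'\) and \(t\ge1\), then \(A'\preceq Ct^KA\).
\end{lemma}

\begin{proof}
We work on \(\R^n/V\). On the inner ellipsoid in \eqref{eq:john} we have \(|u-\ell|\le h\). By convexity, the mean of \(A^{-1}:D^2u\) over the concentric ellipsoid of half the size is at most \(C\). So (T1) gives \(B\), and therefore \(A\in\Gamma\).

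On \(D=\{A[y-z]<2n^2h\}\), consider \(u_j-\ell-A[y-z]/(4n^2)\). Its minimum is at most \(-h\). For large \(j\) it exceeds \(-2h/3\) on \(\partial D\), since \(u\ge\ell\) there and \(u_j\uparrow u\). By \eqref{eq:abp}, \(D^2u_j\ge A/(2n^2)\) on a set of positive measure. Now (T2) gives \(H\).

Finally, let \(H'\) correspond to \(A'\). Then \(B\preceq CtH'\), so (A2) gives \(A'\le CH'\preceq Ct^KB\le Ct^KA\).
\end{proof}

The next lemma replaces the Alexandrov maximum principle.

\begin{lemma}\label{lem:alex}
If \(u(x)\le\ell(x)-h/2\), then \(x+cE\subset\Sigma\).
\end{lemma}

\begin{proof}
Suppose that \(\Sigma\subset\{\nu\cdot(y-x)<d\}\). It suffices to prove \(|\nu\cdot y|\le Cd\) on \(E\). Set
\[
 \ell'(y)=\ell(y)+\frac h{4d}\bigl(\nu\cdot(y-x)-d\bigr),\qquad\Sigma'=\{u<\ell'\}.
\]
The convex set \(\Sigma'\) contains \(x\) and misses the plane \(\nu\cdot(y-x)=d\). Hence \(\Sigma'\subset\Sigma\), and its depth lies in \([h/4,h]\). Since \(u\ge\ell-h\), we have \(-3d<\nu\cdot(y-x)<d\) on \(\Sigma'\). A shape \(A'\) of \(\Sigma'\) therefore satisfies
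\[
 A\le4n^2A',\qquad h\,\nu\nu^T\le16d^2A'.
\]
Lemma~\ref{lem:shape} gives \(A'\preceq CA\), so \(A'\le C\,G(A)\) by Lemma~\ref{lem:algebra}(c). Thus \(h\,\nu\nu^T\le Cd^2G(A)\), as required.
\end{proof}

Suppose now that \(\min(u-\ell)=0\) and that the sets \(\Sigma_h=\{u<\ell+h\}\) are sections. Write \(A_h\), \(G_h=G(A_h)\) and \(E_h\) for the corresponding objects.

\begin{lemma}\label{lem:decay}
There is \(\alpha>0\) such that \(E_h\subset C(h/h')^\alpha E_{h'}\) whenever \(h\le h'\).
\end{lemma}

\begin{proof}
The inclusion \(\Sigma_h\subset\Sigma_{h'}\) gives \(A_{h'}/h'\le n^2A_h/h\). Hence \(E_h\subset CE_{h'}\), by Lemma~\ref{lem:algebra}(b). Let \(h'=2^mh\). Lemma~\ref{lem:alex}, used \(m\) times, gives
\[
 \Sigma_{h'}\supset\Sigma_h+cE_{2h}+\dots+cE_{2^mh}\supset\Sigma_h+cm\,E_h .
\]
Consequently
\[
 A_{h'}/h'\le Cm^{-2}G_h/h\preceq Cm^{-2}A_h/h .
\]
Lemma~\ref{lem:algebra}(b) now yields \(E_h\subset Cm^{-1}E_{h'}\). Fix \(m\) with \(C/m\le1/2\) and iterate.
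\end{proof}

\subsection{The pointwise Hessian bound}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Denote the shape of the given section by \(A_*\). By invariance we may assume that \(x_*=0\), \(\Sigma=\{u<1\}\), \(\min u=0\) and \(G(A_*)=\Id\). Then \(A_*\le k\Id\) and \(\Id\preceq nA_*\). By Lemma~\ref{lem:alex}, \(0\le u\le1\) on a ball \(B_{5\rho}\) with \(\rho\ge c\).

Fix a unit vector \(e\) and \(0<\tau\le\rho\), and put
\[
 \bar u=\tfrac12\bigl(u(\cdot+\tau e)+u(\cdot-\tau e)\bigr),\qquad\psi=2\tau^{-2}(\bar u-u).
\]
On \(B_{3\rho}\) we have \(\psi\ge0\) and \(\int\psi\le C\) by convexity of \(u\), and \(D^2\bar u\in S\) a.e.\ by convexity of \(S\). It suffices to show \(\psi\le C\) on \(B_\rho\). Let \(\beta=n(K+1)\). We claim that there are \(h_0,C_1>0\) such that, for \(x\in B_{2\rho}\) and \(0<h\le h_0\),
\begin{equation}\label{eq:growth}
 \psi(x)>C_1h^{-\beta}\quad\Longrightarrow\quad\sup_{B_{C_1h^\alpha}(x)}\psi>\tfrac54\psi(x).
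\end{equation}

We first construct a domain around \(x\). Take \(p\in\partial u(x)\), and let \(\ell\) be the supporting function of \(u\) with slope \((1-h/8)p\). Then \(u-\ell\) is coercive modulo \(V\), and \((u-\ell)(x)\le h/8\). Since \(|p|\le C\), the section \(\Sigma_1=\{u<\ell+1\}\) contains \(B_c(x)\). Thus \(A_1\le C\Id\preceq CA_*\). Lemma~\ref{lem:shape} gives \(A_*\preceq CA_1\), and hence \(G_1\ge c\Id\). By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:small}
 E_h\subset B_{Ch^\alpha},\qquad G_h\ge ch\,\Id .
\end{equation}
Write \(A=A_h\), \(G=G_h\) and \(\kappa=1/(32n^2)\), and define
\[
 \varphi(y)=u(y)-\ell(y)-\kappa\Bigl(A-\frac G{2n}\Bigr)[y-x],\qquad
 D=\Bigl\{y\in\Sigma_h:G[y-x]<\frac{2nh}\kappa\Bigr\}.
\]
By \eqref{eq:small}, \(D\subset B_{Ch^\alpha}(x)\). For small \(h_0\) this ball lies in \(B_{3\rho}\) and has radius at most \(1/16\). On \(\overline\Sigma_h\) we have \(\kappa A[y-x]\le h/8\), so
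\[
 \varphi(x)\le h/8,\qquad\varphi\ge-h/8\ \text{ in }D,\qquad\varphi\ge7h/8\ \text{ on }\partial D .
\]

Suppose that \(\psi\le\frac54m\) on \(D\), where \(m=\psi(x)>0\). The function \(\Psi=\psi/m-\varphi/h\) is at least \(7/8\) at \(x\) and at most \(3/8\) on \(\partial D\). Define \(\Psi_j\) by replacing \(u\) with \(u_j\) in \(\Psi\), leaving \(\bar u\) unchanged. Then \(\Psi_j\) is semiconvex, and \(|\Psi_j-\Psi|\le1/16\) on \(\overline D\) for large \(j\), by Dini's theorem. Its contact set \(\cC\) for slopes \(|q|\le1\) lies in \(D\). On \(\cC\) we have \(\Psi\ge11/16\), and so \(\psi\ge m/2\).

At almost every point of \(\cC\), put
\[
 X=D^2u_j,\qquad B=D^2\bar u\in S,\qquad Y=-hD^2\Psi_j\ge0,\qquad s=\frac{2h}{\tau^2m}.
\]
The definition of \(\Psi_j\) gives
\[
 (1+s)X=sB+2\kappa\Bigl(A-\frac Gn\Bigr)+\frac\kappa nG+Y .
\]
Here \(A-G/n\succeq0\), so \(X\in\Gamma\). By (T2), \(X\le H\) for some \(H\in\cA\). Pair the identity with \(L_H\) and use \(L_H:B\ge L_H:H\). The terms containing \(s\) cancel, and
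\[
 F(H):\Bigl(\frac\kappa nG+Y\Bigr)\le L_H:H\le K .
\]
By Lemma~\ref{lem:algebra}(a) and \eqref{eq:small}, \(Y\preceq KH\) and \(\Id\preceq Ch^{-1}H\). Choose \(B_*\in\cA\) with \(B_*\le CA_*\le C\Id\). Then (A2) gives \(H\preceq Ch^{-K}B_*\le Ch^{-K}A_*\), and Lemma~\ref{lem:algebra}(c) gives \(Y\le Ch^{-K}\Id\). Now \eqref{eq:abp} shows \(|\cC|\ge ch^\beta\). Hence
\[
 mh^\beta\le C\int_{\cC}\psi\le C,
\]
which proves \eqref{eq:growth}.

Finally, let \(x_0\in B_\rho\), and suppose that \(\psi(x_0)\) is large. Apply \eqref{eq:growth} repeatedly, with \(h=(2C_1/\psi(x_i))^{1/\beta}\). We obtain points with
\[
 \psi(x_{i+1})>\tfrac54\psi(x_i),\qquad|x_{i+1}-x_i|\le C\psi(x_i)^{-\alpha/\beta}.
\]
The steps have total length at most \(C\psi(x_0)^{-\alpha/\beta}\). If this is less than \(\rho\), all the points stay in \(B_{2\rho}\), where \(\psi\) is bounded. This is impossible, so \(\psi(x_0)\le C\).
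\end{proof}

\section{Quotient equations and their limits}\label{sec:quotient}

\subsection{Model equations}

Write \([r]=\{1,\dots,r\}\), and let \(H_I\) denote a principal submatrix. For \(0\le l<k\le n\), a \emph{model of order} \(l\) is a pair of polynomials of one of the following types:
\begin{align*}
 \text{(I)}\quad&P=\sigma_k, &&Q=\sum_{j\le l}a_j\sigma_j, &&a_j\ge0,\ a_l>0;\\
 \text{(II)}\quad&P=\sum_{|I|=k,\ I\supset[s]}\det H_I, &&Q=\sum_{|J|=l,\ J\subset[r]}\det H_J, &&l<r\le s<k .
\end{align*}
Its equation is \(P=Q\). In type (I) the indices form one block. In type (II) they form the blocks \([r]\), \([s]\setminus[r]\) and \([n]\setminus[s]\).

Let \(T\) be diagonal with entries \(t^2,t,1\) on these three blocks. As \(t\to\infty\), suitable multiples of \(\sigma_k(THT)\) and \(\sigma_l(THT)\) converge to the polynomials in (II). Recall that \((\sigma_k/\sigma_j)^{1/(k-j)}\) is concave on the cone of \(\sigma_k\); see \cite{Trudinger}. In both types, therefore, \(P\) is a G\aa rding operator, and
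\[
 g=Q/P
\]
is convex on \(\Gamma\) and nonincreasing for \(\preceq\). Put \(S=\{H\in\Gamma:g(H)\le1\}\).

Let \(\cG\) be the group of block upper triangular matrices with orthogonal diagonal blocks. The maps \(H\mapsto T^THT\), \(T\in\cG\), preserve \(P\) and \(Q\). Every \(H>0\) can be written as
\begin{equation}\label{eq:normal}
 H=T^T\diag(\lambda)\,T,\qquad T\in\cG,
\end{equation}
with \(\lambda\) nonincreasing on each block. The \(\lambda_i=\lambda_i(H)\) are the eigenvalues of the successive Schur complements, so they are homogeneous and nondecreasing functions of \(H\). In both types \(\lambda_1\ge\dots\ge\lambda_{l+1}\) and \(\lambda_k\ge\dots\ge\lambda_n\). Define
\[
 \pi=\lambda_{l+1}\cdots\lambda_k,\qquad
 \gamma_i=\begin{cases}\lambda_{l+1},&i\le l,\\ \lambda_i,&l<i\le k,\\ \lambda_k,&i>k.\end{cases}
\]
The symbol \(\approx\) means equality up to positive constant factors.

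\begin{lemma}\label{lem:diag}
At \(H=\diag(\lambda)\) the matrices \(F\) and \(Dg\) are diagonal, and
\begin{equation}\label{eq:diag}
 P\approx\lambda_1\cdots\lambda_k,\qquad F^{ii}\approx\frac1{\lambda_i+\gamma_i},\qquad
 -\partial_ig\ge\frac c\pi\,\frac{\gamma_i}{\lambda_i+\gamma_i}\,F^{ii}.
\end{equation}
An upper bound for \(g\) gives a positive lower bound for \(\pi\), and a positive lower bound for \(g\) gives an upper bound for \(\pi\).
\end{lemma}

\begin{proof}
Keeping the largest monomials gives the first two relations and \(g\ge c/\pi\). It also gives \(g\le C/\pi\) when \(\pi\ge1\), since in type (I) we then have \(\lambda_{l+1}\ge1\). Let a prime denote evaluation at \(\lambda_i=0\). In type (I), Newton's inequalities give
\[
 \partial_i\log\frac{\sigma_k}{\sigma_l}=\frac{\sigma'_{k-1}\sigma'_l-\sigma'_k\sigma'_{l-1}}{\sigma_k\sigma_l}\ge cF^{ii}\,\frac{\sigma'_l}{\sigma_l},
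\]
and the other terms of \(g\) are nonincreasing. In type (II), \(\partial_i\log(P/Q)=F^{ii}Q'/Q\). The ratios \(\sigma_l'/\sigma_l\) and \(Q'/Q\) are at least \(c\gamma_i/(\lambda_i+\gamma_i)\).
\end{proof}

For \(\Lambda\ge1\), let \(\cA_\Lambda\) consist of the positive semidefinite matrices \eqref{eq:normal} with \(\lambda_1,\dots,\lambda_k>0\), \(g=1\) and \(\lambda_1\le\Lambda\lambda_{l+1}\).

\begin{lemma}\label{lem:structure}
The sets \(S\) and \(\cA_\Lambda\) satisfy \textup{(A1)} and \textup{(A2)} for some \(K\).
\end{lemma}

\begin{proof}
We may take \(H=\diag(\lambda)\). Since \(\pi\approx1\) and \(\lambda_i\le\Lambda\gamma_i\), \eqref{eq:diag} gives \(-Dg(H)\ge cF(H)\). Also \(-Dg(H):H\le k\) by Euler's identity. By convexity of \(g\), (A1) holds with \(L_H=-c^{-1}Dg(H)\).

For (A2) we may assume \(B>0\), by approximation. Lemma~\ref{lem:algebra}(c) gives \(B\le Ct\diag(\lambda_i+\gamma_i)\), so \(\lambda_i(B)\le Ct\lambda_i\) for \(i\le k\). Since \(\pi(B)\ge c\), it follows that \(\lambda_i(B)\ge ct^{-k}\lambda_i\) for \(l<i\le k\). The same bound holds for \(i\le l\), because \(\lambda_i(B)\ge\lambda_{l+1}(B)\) and \(\lambda_i\le\Lambda\lambda_{l+1}\). Thus \(P(B)\ge ct^{-k^2}P(H)\), and Lemma~\ref{lem:algebra}(d) applies.
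\end{proof}

\subsection{Generalized solutions}

We allow \(H\ge0\) to have infinite eigenvalues by using the coordinate
\[
 M=(\Id+H)^{-1}\in[0,\Id],
\]
where brackets denote intervals for the matrix order. This coordinate reverses the order. Define
\[
 \widehat P(M)=\det M\,P(M^{-1}-\Id),\qquad\widehat Q(M)=\det M\,Q(M^{-1}-\Id),\qquad\Phi=\widehat Q-\widehat P .
\]
These are polynomials, since \(P\) and \(Q\) are combinations of minors. Let
\[
 Z=\{M\in[0,\Id]:\Phi\le0\text{ on }[0,M],\ \Phi\ge0\text{ on }[M,\Id]\}.
\]
We call \(M\in[0,\Id]\), or the corresponding \(H\), \emph{regular} if \(\Phi(M)=0<\widehat P(M)\). By monotonicity of \(g\), the set \(Z\) contains every finite regular \(H\).

A linear change \(H\mapsto T^THT\) acts on \(M\) by an order preserving map that is smooth near \([0,\Id]\). Its differential is a congruence, and it multiplies \(\widehat P\) and \(\widehat Q\) by a common positive function. The notions just defined are therefore invariant. By an \emph{equation} we mean a model, up to a linear change and a common positive constant factor in \(P\) and \(Q\).

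\begin{lemma}\label{lem:regular}
For every model the following hold.
\begin{enumerate}
\item[(a)] A regular \(H\) has the form \eqref{eq:normal} with \(\lambda_i\in[0,\infty]\), \(0<\lambda_i<\infty\) for \(l<i\le k\), and \(\pi\approx1\). Moreover \(D\Phi(M)>0\).
\item[(b)] If \(M\in Z\) and \(H\ge B\) for a finite \(B\ge0\) with \(P(B)>0\), then \(H\) is regular.
\item[(c)] \(P\) has a positive lower bound on each bounded subset of \(S\cap\{H\ge0\}\). Every finite \(H\) with \(M\in Z\) is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that finite matrices \(H_j>0\) converge to \(H\) and satisfy
\begin{equation}\label{eq:approx}
 F(H_j)\le C\Id,\qquad g(H_j)\ge c,
\end{equation}
with constants that may depend on \(H\). Write them in the form \eqref{eq:normal}. From \(G(H_j)\ge c\Id\) and \eqref{eq:diag} we get \(\lambda_i(H_j)\ge c\) for \(i\le k\). Since \(\pi\le C\), all \(\gamma_i\approx1\). Next,
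\[
 T_j^{-1}\diag\bigl((\lambda_i+\gamma_i)^{-1}\bigr)T_j^{-T}\le CF(H_j)\le C\Id .
\]
Hence the columns of \(T_j^{-1}\) with index \(i>l\) are bounded. The other columns are unit vectors, and \(|\det T_j|=1\). So a subsequence of \(T_j\) converges in \(\cG\), and \(H\) has the form \eqref{eq:normal}. Furthermore \eqref{eq:diag} gives
\[
 P(H_j)\ge c\det(\Id+H_j),\qquad
 D(\widehat Q/\widehat P)=-(\Id+H_j)\,Dg(H_j)\,(\Id+H_j)\ge c\Id .
\]
These are immediate for diagonal matrices, and the bounded changes \(T_j\) only affect the constants. Thus \(\widehat P(M)>0\), and \(D\Phi(M)>0\) if \(\Phi(M)=0\).

In (a), any sequence \(H_j\to H\) satisfies \eqref{eq:approx}. Indeed \(g(H_j)\to1\), and
\[
 \tr F(H_j)\le\frac{P(H_j+\Id)}{P(H_j)}\le\frac{C\det(\Id+H_j)}{P(H_j)}\longrightarrow\frac C{\widehat P(M)} .
\]
In (b), the matrices \((H^{-1}+\Id/j)^{-1}\) lie between \(B/2\) and \(H\) for large \(j\). They satisfy \eqref{eq:approx} by Lemma~\ref{lem:algebra}(b) and the definition of \(Z\), and so do small positive definite perturbations.

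In (c) it suffices to consider \(H>0\). The \(\lambda_i\) are bounded and \(\pi\ge c\), so \(\lambda_i\ge c\) for all \(i\le k\), and \(P\ge c\). For the last assertion, apply this to \(H+\delta\Id\in S\) and let \(\delta\to0\).
\end{proof}

\begin{definition}
A \emph{generalized solution} is a function \(w\in C^{1,1}_{\rm loc}(\R^n)\) with \(D^2w\in Z\) almost everywhere. A \emph{regular point} is a point at which \(w\) is twice differentiable and \(D^2w\) is regular.
\end{definition}

Such a \(w\) is the Legendre transform of \(u+|x|^2/2\) for a convex lower semicontinuous \(u\) with values in \((-\infty,\infty]\). The map \(y\mapsto(Dw,y-Dw)\) is a bi-Lipschitz parametrization of the graph of \(\partial u\), and \(M=D^2w\) describes its tangent plane. The definition is therefore invariant under translations and dilations of this graph, and under linear changes of \(x\).

\begin{lemma}\label{lem:stable}
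Let \(\Phi_j\to\Phi\) be equations.
\begin{enumerate}
\item[(a)] A locally uniform limit of generalized solutions for \(\Phi_j\) is a generalized solution for \(\Phi\).
\item[(b)] Let \(M\) be regular for \(\Phi\). For large \(j\), all generalized solutions for \(\Phi_j\) are viscosity solutions of \(\cE_j(D^2w)=0\), where \(\cE_j\) is continuous and nondecreasing. On a fixed neighborhood of \(M\), the \(\cE_j\) are analytic, uniformly elliptic and uniformly bounded in \(C^2\), and they have the same zeros as \(\Phi_j\).
\end{enumerate}
\end{lemma}

\begin{proof}
First, if \(M_j\in Z_j\) and \(M_j\to M'\), then \(M'\in Z\). Indeed, each \(N\in[0,M']\) equals \(M'^{1/2}\Theta M'^{1/2}\) with \(0\le\Theta\le\Id\). It is thus a limit of matrices in \([0,M_j]\), and \(\Phi(N)\le0\). The interval \([M',\Id]\) is treated in the same way, using \(\Id-M'\).

(a) Let the limit \(w\) be twice differentiable at \(y\). Apply \eqref{eq:abp} near \(y\) to the differences between \(w_j\) and small perturbations of the Taylor polynomial of \(w\). In the limit we obtain \(M^-\le D^2w(y)\le M^+\) with \(M^\pm\in Z\). By the definition of \(Z\), \(D^2w(y)\in Z\).

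(b) Choose a ball \(\mathcal B\) about \(M\) on which \(D\Phi_j\ge c\Id\) for large \(j\). No \(M'\in Z\setminus\{M\}\) is comparable with \(M\), since moving from \(M\) toward \(M'\) would give \(\Phi\) the wrong sign. By compactness there is a smaller closed ball \(\mathcal B'\) about \(M\) such that, for large \(j\), each element of \(Z_j\) comparable with an element of \(\mathcal B'\) lies in \(\mathcal B\). Put
\[
 Z_j^*=Z_j\cup\bigl(\mathcal B'\cap\{\Phi_j=0\}\bigr),\qquad
 \cE_j(N)=\max_{N'\in Z_j^*}\lambda_{\min}(N-N').
\]
No two elements of \(Z_j^*\) are strictly ordered. If both were in \(Z_j\), the polynomial \(\Phi_j\) would vanish on an open set. Otherwise both would lie in \(\mathcal B\), where \(\Phi_j\) is strictly increasing. Hence \(\cE_j=0\) on \(Z_j^*\), and generalized solutions solve \(\cE_j=0\). Since \(\cE_j(N+t\Id)=\cE_j(N)+t\), near \(M\) the operator is determined by \(\Phi_j(N-\cE_j(N)\Id)=0\). The implicit function theorem completes the proof.
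\end{proof}

By Savin's theorem and elliptic regularity \cite{Morrey}, a generalized solution is real analytic near each regular point.

\subsection{Splitting at an infinite eigenvalue}

If \(l\ge1\), the pair \((\partial P/\partial H_{11},\partial Q/\partial H_{11})\) is a model of order \(l-1\) in the last \(n-1\) variables. We call it the \emph{reduced model}. Its polynomials in the coordinate \(M'\) are \(\widehat P(0\oplus M')\) and \(\widehat Q(0\oplus M')\).

We use the constant rank theorem of Bian and Guan \cite{BG}. It states that the Hessian of a smooth convex solution of an elliptic equation \(\mathcal F(D^2w)=0\) has locally constant rank, provided \(A\mapsto\mathcal F(A^{-1})\) is locally convex at those \(A>0\) with \(A^{-1}\) near the values of \(D^2w\). We need no information on the direction of the kernel.

\begin{lemma}\label{lem:split}
Let \(w\) be a generalized solution of a model, and suppose \(\det D^2w=0\) at a regular point. Then \(l\ge1\). After a translation and a change of variables in \(\cG\), the function \(w\) is independent of \(y_1\), and it is a generalized solution of the reduced model with a regular point.
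\end{lemma}

\begin{proof}
We may assume that the point is \(0\), that \(Dw(0)=0\), and that \(H=\diag(\lambda)\) there. By Lemma~\ref{lem:regular}(a), exactly the first \(m\) entries are infinite, where \(1\le m\le l\). Near \(D^2w(0)\), the operator \(\mathcal F=\widehat Q/\widehat P-1\) is smooth and elliptic. For nearby \(M>0\) we have \(M^{-1}-\Id\in\Gamma\), because these \(M\) form a connected set on which \(\widehat P>0\) and which meets \(\{0<M<\Id\}\). Hence \(\mathcal F(A^{-1})=g(A-\Id)-1\) is locally convex, and \(D^2w\) has rank \(n-m\) near \(0\).

It follows that \(Dw\) maps a neighborhood of \(0\) onto an analytic manifold \(\cN\), with tangent space \(\{x_1=\dots=x_m=0\}\) at \(0\). The Legendre transform \(w^*\) is analytic on \(\cN\). For every \(t\), the restriction of \(w^*(x)-tx_1\) to \(\cN\) has a critical point at \(0\). Write its Hessian as \(\Id+A_t\). Then \(A_t\) is affine in \(t\), and
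\[
 J=\{t:A_t\ge0\}
\]
is a closed interval containing \(0\).

For \(y\) near \(Je_1\), the implicit function theorem gives a critical point of \(x\cdot y-w^*(x)\) on \(\cN\) close to \(0\). Let \(\tilde w(y)\) be the critical value. Then \(\tilde w\) is analytic, \(\tilde w\le w\), and \(\tilde w=w\) near \(0\). Also
\begin{equation}\label{eq:fiber}
 \tilde w(te_1)=w(0),\qquad D^2\tilde w(te_1)=0_m\oplus(\Id+A_t)^{-1}.
\end{equation}
By analyticity, \(\Phi(D^2\tilde w)=0\) near \(Je_1\). Since \(D^2w\le\Id\), the point \(0\) is interior to \(J\).

We claim that the matrices in \eqref{eq:fiber} are regular for \(t\in J\). Let \((P',Q')\) be the model reduced \(m\) times. Then \(P'(A_t)=Q'(A_t)\) and \(P'(A_0)>0\). In the interior of \(J\), the matrix \(A_t\) is bounded below by a positive multiple of \(A_0\), so \(P'(A_t)>0\). Lemma~\ref{lem:regular}(c), applied to \((P',Q')\), extends this to the endpoints. The claim follows.

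Suppose that \(t\in J\) and \(w(te_1)=\tilde w(te_1)\). By Lemma~\ref{lem:stable}(b), near \(te_1\) both functions solve an equation that is uniformly elliptic near \(D^2\tilde w\). Hopf's barrier, taken with small amplitude, gives \(w=\tilde w\) near \(te_1\). By connectedness this holds for every \(t\in J\). The inequality \(D^2w\le\Id\) and \eqref{eq:fiber} then show that \(J\) is open. Hence \(J=\R\).

The convex function \(w\) is constant on the line \(\R e_1\), so it is independent of \(y_1\). The remaining assertions follow from the definitions.
\end{proof}

\section{Entire solutions}\label{sec:entire}

\begin{proposition}\label{prop:tame}
Every tame function is a quadratic polynomial.
\end{proposition}

\begin{proof}
Take sections \(\Sigma_h\) as in Lemma~\ref{lem:decay}, and a minimum point \(x_*\) of \(u-\ell\). That lemma shows that the sets \(x_*+cE_h\) exhaust \(\R^n\) as \(h\to\infty\). On them \(D^2u\le CG_h\), by Theorem~\ref{thm:interior}.

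Fix a point at which \(B=D^2u\in\cA\), and choose \(H_h\in\cA\) with \(A_h\le CH_h\). For large \(h\) we have \(B\le CG_h\preceq CH_h\), so (A2) gives \(H_h\preceq CB\). Thus \(G_h\preceq CB\), and \(G_h\le C\,G(B)\) by Lemma~\ref{lem:algebra}(c). Hence \(D^2u\) takes its values a.e.\ in a bounded set \(\cK\subset\cA\).

For \(H\in\cK\), Lemma~\ref{lem:algebra}(b) gives \(L_H\ge F(H)\ge c\Id\), with constants now depending on \(u\). Also \(H\preceq CB\), so \(B\preceq CH\) by (A2). Therefore \(\Id\preceq CH\) and \(\tr L_H\le CK\). Lemma~\ref{lem:EK} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(S=S_P\), \(\cA=\{H\ge0:P(H)=1\}\) and \(L_H=F(H)\). Concavity of \(\log P\) gives (A1), and Lemma~\ref{lem:algebra}(d) gives (A2). Condition (T1) holds by Alexandrov's theorem. For (T2), use the Moreau envelopes
\[
 u_j(x)=\min_y\bigl(u(y)+\tfrac j2|x-y|^2\bigr).
\]
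They are convex \(C^{1,1}\) supersolutions, so \(P(D^2u_j)\le1\) a.e. Where this value is positive, we take \(H\) to be the multiple of \(D^2u_j\) with \(P(H)=1\). Thus \(u\) is tame, and Proposition~\ref{prop:tame} applies.
\end{proof}

This proof also covers a convex lower semicontinuous \(u\) that takes the value \(+\infty\). It suffices that \(u\) be finite on a ball, a subsolution in the interior of \(\{u<\infty\}\), and a supersolution at every point of that set.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
We may assume \(\min v=v(0)=0\). For large \(h\) we have \(|u-v|\le\eps(v+h)\) on \(\R^n\). Let \(A\) be a shape of \(\Sigma=\{v<h\}\), put \(G=G(A)\), and let \(E\) be the corresponding ellipsoid.

Consider a section \(\{v<\ell\}\subset\Sigma\) with depth at least \(h/4\), shape \(A'\) and center \(z\). If \(\eps<1/32\), then \(u-\ell-2A'[y-z]\) has an interior maximum in the inner ellipsoid. Likewise \(u-\ell-A'[y-z]/(2n^2)\) has an interior minimum in the section. Hence \(P(A')\approx1\). By Lemma~\ref{lem:algebra}(d), these shapes satisfy the comparison in Lemma~\ref{lem:shape}. The proof of Lemma~\ref{lem:alex} therefore gives \(cE\subset\Sigma\).

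Set \(\tilde u(y)=h^{-1}u(\sqrt h\,G^{-1/2}y)\), define \(\tilde v\) in the same way, and put \(\tilde P(X)=P(G^{1/2}XG^{1/2})\). Then
\[
 \tilde P(D^2\tilde u)=1,\qquad|\tilde u-\tilde v|\le\eps(1+\tilde v),\qquad\tilde v\ge0,\qquad\tilde v\le1\ \text{ on }B_c .
\]
Since \(A/k\le G\preceq nA\), we have \(\tilde P(\Id)\approx1\) and \(D\tilde P(\Id)\ge c\Id\). Also \(|\tilde P(X)|\le\tilde P(\Id)\|X\|^k\). So \(\tilde P\) lies in a compact family of G\aa rding operators that depends only on \(n,k\).

We claim that \(D^2\tilde u\le C\Id\) on \(B_1\) if \(\eps\le\eps(n,k)\). Otherwise, take examples with \(\eps_j\to0\) and Hessians unbounded on \(B_1\). Along a subsequence, \(\tilde P_j\to P_\infty\), and \(\tilde v_j\) epi-converges to a convex function \(v_\infty\) that is finite on \(B_c\). The functions \(\tilde u_j\) have the same epi-limit, and they converge locally uniformly in the interior of \(\{v_\infty<\infty\}\). By viscosity stability and the remark before this proof, \(v_\infty\) is a quadratic solution for \(P_\infty\). Apply Savin's theorem to the operators \(X\mapsto\sup\{t:X-t\Id\in S_{\tilde P_j}\}\) near \(D^2v_\infty\). It bounds \(D^2\tilde u_j\) on \(B_1\), a contradiction.

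Thus \(D^2u\le CG\) on \(E\) for all large \(h\). In particular \(D^2u(0)\preceq CA\). Parts (d) and (b) of Lemma~\ref{lem:algebra} give \(G\le C\,G(D^2u(0))\). Hence the ellipsoids \(E\) exhaust \(\R^n\), and \(D^2u\) is bounded above. Since \(F(\Id):D^2u>0\), it is also bounded below. Lemma~\ref{lem:EK}, with \(L_H=F(H)\), completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
The Legendre transform of \(u+|x|^2/2\) is a generalized solution of a model of type (I), and all its points are regular. It therefore suffices to prove the following statement: \emph{a generalized solution \(w\) of any model, having a regular point, is a quadratic polynomial.} We induct on the order \(l\).

Suppose first that \(\lambda_1\le\Lambda\lambda_{l+1}\) at all regular points, for some \(\Lambda\). This is automatic when \(l=0\). Let \(u=w^*-|x|^2/2\). At a regular point \(D^2w>0\), so \(u\) is finite on a ball. The Lipschitz map \(Dw\) takes null sets to null sets, so Lemma~\ref{lem:regular}(c) gives (T1) for \(\cA_\Lambda\). The Moreau envelopes of \(u\) satisfy, almost everywhere,
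\[
 D^2u_j=(H^{-1}+\Id/j)^{-1}\le H,
\]
where \((\Id+H)^{-1}=D^2w\in Z\) at the corresponding point of the graph. If \(P(D^2u_j)>0\), this point is regular by Lemma~\ref{lem:regular}(b), and so \(H\in\cA_\Lambda\). Hence \(u\) is tame. Lemma~\ref{lem:structure} and Proposition~\ref{prop:tame} show that it is quadratic.

Suppose next that \(\lambda_1/\lambda_{l+1}\to\infty\) along a sequence of regular points, the value \(\infty\) being allowed. Assume that \(w\) is not quadratic. Move the \(j\)-th point to the origin and make \(H\) diagonal by an element of \(\cG\). Then rescale the variables so that \(H\) becomes \(\diag(\lambda_i/\gamma_i)\), and divide the equation by \(P(\diag\gamma)\). We obtain equations \(\Phi_j\) and generalized solutions \(w_j\) with \(w_j(0)=0\), \(Dw_j(0)=0\) and \(D^2w_j(0)=M_j\). Since \(\pi\approx1\), the coefficients of \(\Phi_j\) are bounded. By \eqref{eq:diag}, \(\widehat P_j(M_j)\ge c\).

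Pass to a subsequence along which \(M_j\to M\), \(\Phi_j\to\Phi\), and all ratios \(\gamma_i/\gamma_{i'}\) converge in \([0,\infty]\). We check that \(\Phi\) is an equation of order \(l\). If the model has type (I) and \(\gamma_1/\gamma_n\) stays bounded, then all \(\gamma_i\approx1\), and \(\Phi\) is a linear image of the same model. In the other cases, let \([r']\) be the indices of the first block with \(\gamma_i\approx\gamma_1\), and let \([n]\setminus[s']\) be those of the last block with \(\gamma_i\approx\gamma_n\). Then \(l<r'\le s'<k\). The minors that survive in \(P\) are those with \(I\supset[s']\). Those that survive in \(Q\) have \(|J|=l\) and \(J\subset[r']\); in type (I) the lower order terms disappear because \(\gamma_1\to\infty\). A diagonal change of variables and a dilation make all surviving coefficients equal. So \(\Phi\) is a model of type (II), up to the allowed changes. The matrix \(M\) is regular for \(\Phi\), and \(\det M=0\).

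By Lemma~\ref{lem:stable}(b), Savin's theorem applies at \(M_j\) with a threshold \(\epsilon\) independent of \(j\). The continuous function
\[
 \omega_j(R)=R^{-2}\sup_{B_R}\bigl|w_j-\tfrac12M_j[y]\bigr|
\]
tends to zero as \(R\to0\). If it never exceeded \(\epsilon\), Savin's estimate on large balls would make \(w_j\) quadratic. After a dilation we may therefore assume \(\omega_j(1)=\epsilon\). Since \(0\le D^2w_j\le\Id\), a subsequence converges locally uniformly to a generalized solution \(w_\infty\) for \(\Phi\), by Lemma~\ref{lem:stable}(a). Savin's estimate gives \(C^2\) convergence near the origin. Thus
\[
 D^2w_\infty(0)=M,\qquad\sup_{B_1}\bigl|w_\infty-\tfrac12M[y]\bigr|=\epsilon .
\]
Lemma~\ref{lem:split} reduces \(w_\infty\) to a solution of a model of order \(l-1\) with a regular point. By induction \(w_\infty\) is quadratic, so it equals \(\frac12M[y]\). This contradiction completes the proof.
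\end{proof}

\end{document}
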